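\documentclass{amsproc}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\NN}{\mathcal{N}}
\begin{document}
\title[Lengths and diameters of solutions to the Ricci flow]{Lower bounds for lengths and diameters of solutions to the Ricci flow with infinite $\pi_{1}(M^{n})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

On a compact quotient of the Heisenberg group of dimension $2m+1$, the Ricci flow $\partial_{t}g=-2\operatorname{Rc}(g)$ has the explicit solution
\begin{equation}
g(t)=a(t)\sum_{i=1}^{m}(dx_{i}^{2}+dy_{i}^{2})+a(t)^{-m}\vartheta^{2},\qquad a(t)=(1+(m+2)t)^{\frac{1}{m+2}},\label{heis}
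\end{equation}
where $d\vartheta=\sum dx_{i}\wedge dy_{i}$. (See \cite{Payne,Williams}.) The circle fiber, which has infinite order in $\pi_{1}$ but is torsion in homology, shrinks no faster than a power of $t$, while the loops in the base grow. One suspects that this behavior is dictated by the fundamental group and does not depend on the symmetry of the metric.

Throughout, $(M^{n},g(t):0\leq t<T)$ is a Ricci flow on a closed connected manifold, with $T\leq\infty$. No curvature bound is assumed. Let $L_{\alpha}(g)$ be the least length of a curve representing $\alpha\in H_{1}(M;\mathbb{Z})$. Ilmanen and Knopf \cite{IK} proved that
\begin{equation}
L_{\alpha}(g(t))\geq c>0\quad\text{for all }t\text{, if }\alpha\text{ has infinite order.}\label{IK}
\end{equation}
Thus the diameter is bounded below when $b_{1}(M)>0$. We improve this result in three ways.

The first replaces homology by homotopy. Let $\Gamma_{\ell}(x,t)\subseteq\pi_{1}(M,x)$ be the subgroup generated by the loops at $x$ of $g(t)$-length at most $\ell$.

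\begin{theorem}
\label{Loops}There are positive constants $c,C$ depending only on $g(0)$, and $\varepsilon_{n}$ depending only on $n$, such that the following hold for all $x\in M$ and $t\in[0,T)$.
\begin{enumerate}
\item[(a)] If $\ell\leq c(1+t)^{-(n-1)/2}$, then $\Gamma_{\ell}(x,t)$ is finite, of order at most $C(1+t)^{n/2}$.
\item[(b)] If $\ell\leq\varepsilon_{n}\sqrt{t}$, then $\Gamma_{\ell}(x,t)$ is virtually nilpotent, of Hirsch length at most $n$.
\end{enumerate}
\end{theorem}

For $T<\infty$, part (a) extends (\ref{IK}), with a single constant, to all loops of infinite order in $\pi_{1}(M)$. For $T=\infty$, example (\ref{heis}) shows that some power of $t$ must be lost. Part (b) is a Margulis lemma in which elapsed time takes the place of a curvature bound.

The second improvement allows homology of any degree $k\geq1$. For $\alpha\in H_{k}(M;\mathbb{R})$, let $V_{\alpha}(g)$ be the infimum of the volumes of the smooth real cycles representing $\alpha$. Fix a word metric on $\Gamma=\pi_{1}(M)$. A homogeneous alternating cocycle $\kappa:\Gamma^{k+1}\rightarrow\mathbb{R}$ defines a class $[\kappa]\in H^{k}(M;\mathbb{R})$. Let $G_{\kappa}(r)<\infty$ be the maximum of $|\kappa|$ over tuples of diameter at most $r$.

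\begin{theorem}
\label{Cycles}There is $C$, depending only on $g(0)$ and the word metric, such that for all $\kappa$, $\alpha$, and $t\in[0,T)$,
\[
|\langle[\kappa],\alpha\rangle|\leq C\,\frac{G_{\kappa}(C\sqrt{1+t})}{(1+t)^{k/2}}\,V_{\alpha}(g(t)).
\]
\end{theorem}

So a class with nonzero image in $H_{k}(\Gamma;\mathbb{R})$ cannot shrink away in finite time. If it is detected by a cocycle of polynomial growth of degree $d$, then $V_{\alpha}(g(t))\geq c(1+t)^{(k-d)/2}$. Products of flat $d$-tori with hyperbolic manifolds attain this rate. The case $k=d=1$ gives (\ref{IK}).

The third improvement shows that a relation in the cohomology ring forces growth.

\begin{theorem}
\label{Growth}Let $m\geq1$, and let $\Phi^{1},\dots,\Phi^{2m}\in H^{1}(M;\mathbb{Q})$ be linearly independent classes with $\sum_{i=1}^{m}\Phi^{2i-1}\cup\Phi^{2i}=0$. Suppose that $T=\infty$ and $\diam(M,g(t))=O(t^{1/2-\eta})$ for some $\eta>0$. Then there is $c>0$ such that
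\[
\prod_{b=1}^{2m}L_{\alpha_{b}}(g(t))\geq c(1+t)^{\frac{m}{m+2}}\qquad\text{and}\qquad\diam(M,g(t))\geq c(1+t)^{\frac{1}{2m+4}}
\]
for all $t\geq0$ and all $\alpha_{1},\dots,\alpha_{2m}\in H_{1}(M;\mathbb{Z})$ with $\det\langle\Phi^{a},\alpha_{b}\rangle\neq0$.
\end{theorem}

Both exponents are attained by (\ref{heis}). For the diameter we obtain the following, where $\delta_{n}=1/(n+3)$ for odd $n$ and $\delta_{n}=1/(n+2)$ for even $n$.

\begin{corollary}
\label{Diameter}Write $D(t)=\diam(M,g(t))$.
\begin{enumerate}
\item[(a)] If $\pi_{1}(M)$ is infinite, then $D(t)\geq c>0$ on $[0,T)$.
\item[(b)] If $\pi_{1}(M)$ is not virtually abelian and $T=\infty$, then either $D(t)\geq ct^{\delta_{n}}$ for some $c>0$ and all $t$, or $\limsup_{t\rightarrow\infty}\log D(t)/\log t\geq1/2$. In particular, $D(t)$ is not $o(t^{\delta_{n}})$.
\item[(c)] Unless $\pi_{1}(M)$ is virtually nilpotent of Hirsch length at most $n$, one has $D(t)\geq\frac{1}{2}\varepsilon_{n}\sqrt{t}$ on $[0,T)$.
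\end{enumerate}
\end{corollary}

The exponents $0$, $\delta_{n}$, and $1/2$ are optimal in every dimension $n\geq3$. They are realized by flat tori, by (\ref{heis}) or its product with a circle, and by hyperbolic manifolds.

Let us compare these statements with earlier work. Lemmas 3 and 4 of \cite{IK} already apply to some homologically trivial loops: for all time to those of positive stable length, and for finite time to those whose powers have unbounded minimal length. The bounds then depend on the loop. Chow and Wan \cite{CW} recently found the sharp three-dimensional form of the first of these lemmas for the systole. Perelman's noncollapsing theorem \cite{P} restricts short loops in finite time where the curvature is controlled. The closest predecessor of Theorem \ref{Loops} is Bamler's theorem \cite{B21} that noncollapsed ancient flows have finite fundamental group. We use his method of counting deck transformations by Nash entropy, and part (a) is a quantitative adaptation of it. For part (b) we make the count two-sided, so that it remains useful under arbitrary collapse. Under a lower Ricci bound, the Margulis lemma is due to Kapovitch and Wilking \cite{KW}, who also bound the index of the nilpotent subgroup. Our route through approximate groups is that of Breuillard, Green, and Tao \cite{BGT}. Theorem \ref{Cycles} applies Gromov's smoothing technique \cite{G} to the conjugate heat kernel.

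Immortal flows have been studied under curvature and diameter bounds \cite{L10,Huang} and for left-invariant metrics on nilpotent groups \cite{Payne,Williams,Lauret}. In dimension three much more is known: Bamler \cite{B18} proved that the curvature is $O(1/t)$, and Lott \cite{L26} determined the blowdown limits of arbitrary immortal flows on flat, Nil, and Sol manifolds. To our knowledge, Theorems \ref{Loops}(b) and \ref{Growth} had no counterpart for general flows in higher dimensions.

Sections \ref{Homotopy} and \ref{Homology} prove Theorems \ref{Loops} and \ref{Cycles} by working on the universal cover. Section \ref{Cohomology} proves Theorem \ref{Growth} and Corollary \ref{Diameter}. It evolves $1$-forms by the heat equation, as in \cite{IK}, and exploits the gradient term that is discarded there. Section \ref{Conclusion} lists what remains open.

\section{The homotopy estimate\label{Homotopy}}

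The following facts hold both on $M$ and on its universal cover $\tilde{M}$. Write $\square=\partial_{t}-\Delta$. If $\square f=0$ on $[s,t]$, with $f$ and $\nabla f$ bounded, then $|\nabla f|^{2}$ and $2(t-s)|\nabla f|^{2}+f^{2}$ are subsolutions. Hence
\begin{equation}
\sup|\nabla f(t)|\leq\min\Big\{\sup|\nabla f(s)|,\ \frac{\sup|f(s)|}{\sqrt{2(t-s)}}\Big\}.\label{grad}
\end{equation}
Let $K(x,t;y,s)$ be the heat kernel, and let $\nu_{x,t;s}$ be the probability measure $K(x,t;\cdot,s)\,dV_{g(s)}$. The pointed Nash entropy is
\[
\NN_{x,t}(\tau)=-\int\log K(x,t;\cdot,t-\tau)\,d\nu_{x,t;t-\tau}-\frac{n}{2}\log(4\pi e\tau).
\]
Let $d_{s}$ be the distance of $g(s)$, let $d_{s}^{W}$ be the associated $1$-Wasserstein distance, and put $H=(n-1)\pi^{2}/2+4$. We quote four results from \cite{B20}. They are valid for complete flows with bounded curvature on compact time intervals, hence on $\tilde{M}$; see \cite[Appendix A]{B21} and \cite{MZ,CMZ}.

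\begin{enumerate}
\item[(B1)] (Lemma 2.7.) The function $s\mapsto d_{s}^{W}(\nu_{x,t;s},\nu_{y,t;s})$ is nondecreasing and at most $d_{t}(x,y)$.
\item[(B2)] (Section 3.) One has $\iint d_{s}^{2}\,d\nu_{x,t;s}\,d\nu_{x,t;s}\leq H(t-s)$. So there is a point $z$, called a \emph{center} of $\nu_{x,t;s}$, with $\int d_{s}^{2}(z,\cdot)\,d\nu_{x,t;s}\leq H(t-s)$.
\item[(B3)] (Proposition 5.2.) One has $\NN_{x,t}\leq0$ and
\[
-\frac{n}{2\tau}+\inf R(\cdot,t-\tau)\leq\NN_{x,t}^{\prime}(\tau)\leq0.
\]
\item[(B4)] (Theorems 6.2 and 8.1, Corollary 5.11.) If $0<r\leq\sqrt{t}/2$, $s=t-r^{2}$, $\lambda\geq1$, and $z$ is a center of $\nu_{x,t;s}$, then
\begin{align*}
\Vol_{s}B_{s}(z,\sqrt{2H}\,r)&\geq c(n)\,r^{n}\exp\NN_{x,t}(r^{2}),\\
\Vol_{s}B_{s}(z,\lambda r)&\leq C(n,\lambda)\,r^{n}\exp\NN_{z,s}(r^{2}),\\
\NN_{z,s}(r^{2})&\leq\NN_{x,t}(2r^{2})+C(n).
\end{align*}
\end{enumerate}
The constants in (B4) do not depend on the flow because the scalar curvature satisfies $R\geq-n/t\geq-n/(4r^{2})$ on $[t/2,t]$. Put $b=\sqrt{2H}$. For $b\leq\lambda\leq7b$, (B3) and (B4) give
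\begin{equation}
C(n)^{-1}\leq\frac{\Vol_{s}B_{s}(z,\lambda r)}{r^{n}\exp\NN_{x,t}(r^{2})}\leq C(n).\label{vol}
\end{equation}

Now fix $t>0$, a point $x\in M$, and a lift $\tilde{x}$. Identify $\Gamma=\pi_{1}(M,x)$ with the deck group, and abbreviate $\NN=\NN_{x,t}$ and $\tilde{\NN}=\NN_{\tilde{x},t}$. For $0<r\leq\sqrt{t}/2$ and $s=t-r^{2}$, define
\[
|\gamma|_{r}:=d_{s}^{W}(\nu_{\tilde{x},t;s},\nu_{\gamma\tilde{x},t;s}),\qquad S_{r}:=\{\gamma\in\Gamma:|\gamma|_{r}\leq4br\}.
\]
Since $\Gamma$ acts by isometries, $|\cdot|_{r}$ is symmetric and subadditive. By (B1), it is nonincreasing in $r$, and $|\gamma|_{r}\leq d_{t}(\tilde{x},\gamma\tilde{x})$. In particular, $S_{r}$ contains the class of every loop at $x$ of $g(t)$-length at most $r$. We write $S^{k}$ for the set of $k$-fold products of elements of $S$.

\begin{lemma}
\label{Count}There is $C_{1}=C_{1}(n)$ such that
\[
\#S_{r}\leq C_{1}e^{-\NN(r^{2})}\qquad\text{and}\qquad\#S_{r}^{k}\leq C_{1}k^{n}\,\#S_{r}
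\]
whenever $k\geq1$ is an integer and $kr\leq\sqrt{t}/2$.
\end{lemma}

\begin{proof}
Let $\tilde{z}$ be a center of $\nu_{\tilde{x},t;s}$. The covering map is $1$-Lipschitz and pushes $\nu_{\tilde{x},t;s}$ to $\nu_{x,t;s}$, so the image $z$ of $\tilde{z}$ is a center of the latter. Put $\Gamma(\lambda)=\{\gamma:d_{s}(\tilde{z},\gamma\tilde{z})\leq\lambda r\}$. By (B2), the numbers $|\gamma|_{r}$ and $d_{s}(\tilde{z},\gamma\tilde{z})$ differ by at most $2br$. Thus
\[
\Gamma(2b)\subseteq S_{r}\subseteq\Gamma(6b).
\]
Each point of $B_{s}(z,br)$ has a lift $\tilde{y}\in B_{s}(\tilde{z},br)$. If $\gamma\tilde{y}$ also lies in this ball, then $\gamma\in\Gamma(2b)$. If $\gamma\in\Gamma(6b)$, then $\gamma\tilde{y}\in B_{s}(\tilde{z},7br)$. Integrating over $B_{s}(z,br)$, we get
\[
\Vol_{s}B_{s}(\tilde{z},br)\leq\#S_{r}\cdot\Vol_{s}B_{s}(z,br)\leq\Vol_{s}B_{s}(\tilde{z},7br).
\]
By (\ref{vol}), applied on $M$ and on $\tilde{M}$,
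\begin{equation}
\big|\log\#S_{r}-\tilde{\NN}(r^{2})+\NN(r^{2})\big|\leq C(n).\label{two-sided}
\end{equation}
The first claim follows because $\tilde{\NN}\leq0$. For the second, note that $S_{r}^{k}\subseteq S_{kr}$. By (B3),
\[
\tilde{\NN}(k^{2}r^{2})\leq\tilde{\NN}(r^{2}),\qquad\NN(k^{2}r^{2})\geq\NN(r^{2})-n\log k-\frac{n}{4}.
\]
Now apply (\ref{two-sided}) at the scales $r$ and $kr$.
\end{proof}

We also need the following theorem \cite[Corollary 1.7]{BGT}. \emph{If $S$ is a finite nonempty subset of a group and $\#S^{2}\leq\Lambda\,\#S$, then $S$ is covered by at most $w(\Lambda)$ right cosets of a subgroup that has a finite normal subgroup with nilpotent quotient.} Such a subgroup is called finite-by-nilpotent, and is virtually nilpotent. We bound the Hirsch length by a direct argument; see \cite{TT} for a general theory of such bounds.

\begin{proof}
[Proof of Theorem \ref{Loops}]Let $A=\{\gamma:d_{t}(\tilde{x},\gamma\tilde{x})\leq\ell\}$. This finite symmetric set contains $1$ and generates $G:=\Gamma_{\ell}(x,t)$. We have $A^{j}\subseteq S_{r}$ whenever $j\ell\leq r$.

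(a) We may take $T$ maximal. Put $t_{0}=\min\{1,T/2\}$. On $[0,t_{0}]$ the metrics are uniformly equivalent, so $G$ is trivial if $c$ is small. For $t\geq t_{0}$, the maximum principle gives $K(x,t;y,0)\leq\max K(\cdot,t_{0};\cdot,0)$. So with $r=\sqrt{t}/2$,
\[
\NN(r^{2})\geq\NN(t)\geq-C-\frac{n}{2}\log t.
\]
By Lemma \ref{Count}, $j:=\#S_{r}\leq Ct^{n/2}$. If $c$ is small, then $j\ell\leq r$, whence $\#A^{j}\leq j$. So the inclusions $A^{0}\subseteq A^{1}\subseteq\dots\subseteq A^{j}$ are not all strict. Therefore $G=A^{j}$, and $\#G\leq j$.

(b) Assume $t>0$. Fix the dimensional constants
\[
w=w(2^{n}C_{1}),\quad p=4^{n+1},\quad N>C_{1}(2p(n+1))^{n},\quad k=2p(n+1)N,
\]
with $w$ and $N$ integers. Put $\varepsilon_{n}=1/(2kw)$, $r=\sqrt{t}/(2k)$, and $S=S_{r}$. Then $A^{w}\subseteq S$.

By Lemma \ref{Count} and \cite{BGT}, $S$ is covered by $w$ right cosets of a finite-by-nilpotent group $G_{0}$. The group $G_{1}=G\cap G_{0}$ is also finite-by-nilpotent, and $A^{w}$ meets at most $w$ of its right cosets. So the increasing sequence $G_{1}A^{j}$ stabilizes at some $j\leq w-1$. Thus $G=G_{1}A^{w-1}$ and $[G:G_{1}]\leq w$, so $G$ is virtually nilpotent. By Schreier's lemma, $G_{1}$ is generated by $G_{1}\cap A^{2w-1}\subseteq S^{2}$.

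Let $G_{j+1}=[G_{1},G_{j}]$ and $U_{j}=(G_{j}/G_{j+1})\otimes\mathbb{R}$. Since $G_{j}$ is finite for large $j$, the Hirsch length of $G$ is $\sum_{j\geq1}\dim U_{j}$. Suppose it exceeds $n$. Because $U_{j}=0$ implies $U_{j+1}=0$, we then have $\sum_{j\leq n+1}\dim U_{j}\geq n+1$.

The space $U_{j}$ is spanned by the commutators of weight $j$ in the generators of $G_{1}$, and these lie in $S^{4^{j}}$. So for each $j\leq n+1$ we can choose elements of $G_{j}\cap S^{p}$ whose images form a basis of $U_{j}$. Choose them to maximize the absolute value of the determinant. By Cramer's rule, every element of $G_{j}\cap S^{p}$ then has coordinates in $[-1,1]$ with respect to this basis. List the chosen elements in order of nondecreasing $j$, and call the first $n+1$ of them $v_{0},\dots,v_{n}$. For $a\in\{0,\dots,N-1\}^{n+1}$, set
\[
\gamma_{a}=v_{0}^{2a_{0}}\cdots v_{n}^{2a_{n}}.
\]
Suppose $a$ and $a^{\prime}$ first differ in place $i$, and $v_{i}$ was chosen for $U_{j}$. Then $\gamma_{a}^{-1}\gamma_{a^{\prime}}$ lies in $G_{j}$, and its coordinate along $v_{i}$ is $2(a_{i}^{\prime}-a_{i})\notin[-1,1]$. Hence $\gamma_{a}^{-1}\gamma_{a^{\prime}}\notin S^{2}$. The sets $\gamma_{a}S\subseteq S^{k}$ are therefore disjoint, and Lemma \ref{Count} gives $N^{n+1}\leq C_{1}k^{n}$. This contradicts the choice of $N$.
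\end{proof}

\section{The homology estimate\label{Homology}}

We convert cocycles into differential forms using a partition of unity adapted to $g(t)$. In this section, $C$ depends only on $g(0)$ and the word metric.

\begin{lemma}
\label{Partition}For each $t\in[0,T)$, there is a smooth, locally finite, $\Gamma$-equivariant partition of unity $(p_{\gamma})_{\gamma\in\Gamma}$ on $\tilde{M}$ such that
\[
\sum_{\gamma}|dp_{\gamma}(v)|\leq\frac{C|v|_{g(t)}}{\sqrt{1+t}}
\]
for all tangent vectors $v$, and such that $\gamma$ and $\gamma^{\prime}$ are at word distance at most $C\sqrt{1+t}$ whenever the supports of $p_{\gamma}$ and $p_{\gamma^{\prime}}$ meet.
\end{lemma}

\begin{proof}
Fix $o\in\tilde{M}$, $r_{0}\geq1$, and a smooth equivariant partition of unity $(\chi_{\gamma})$ with $\chi_{\gamma}$ supported in $B_{0}(\gamma o,r_{0})$. This serves for $t=0$. For $t>0$, define smooth functions
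\[
f_{\gamma}(x)=\int\chi_{\gamma}\,d\nu_{x,t;0},\qquad\rho_{\gamma}(x)=\int d_{0}(\gamma o,\cdot)\,d\nu_{x,t;0}.
\]
Then $\sum f_{\gamma}=1$. Applying (\ref{grad}) to every finite sum $\sum\pm\chi_{\gamma}$ gives
\[
\sum_{\gamma}|df_{\gamma}(v)|\leq C(1+t)^{-1/2}|v|_{g(t)}.
\]
By (B1), each $\rho_{\gamma}$ is $1$-Lipschitz for $g(t)$. By (B2),
\[
\sum_{\gamma}f_{\gamma}(x)\rho_{\gamma}(x)\leq\iint(r_{0}+d_{0})\,d\nu_{x,t;0}\,d\nu_{x,t;0}\leq r:=r_{0}+\sqrt{Ht}.
\]
Fix a smooth function $\lambda:\mathbb{R}\rightarrow[0,1]$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. Put $w_{\gamma}=f_{\gamma}\,\lambda(\rho_{\gamma}/r)$. Markov's inequality gives $\sum w_{\gamma}\geq1/2$, so the functions $p_{\gamma}=w_{\gamma}/\sum w_{\gamma^{\prime}}$ satisfy the derivative bound. On the support of $p_{\gamma}$ we have $\rho_{\gamma}\leq3r$. Since $d_{0}(\gamma o,\gamma^{\prime}o)\leq\rho_{\gamma}+\rho_{\gamma^{\prime}}$ and the orbit map is a quasi-isometry, the statement about supports and the local finiteness follow.
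\end{proof}

\begin{proof}
[Proof of Theorem \ref{Cycles}]By the usual \v{C}ech--de Rham formula, the $\Gamma$-invariant form
\[
\sum_{\gamma_{0},\dots,\gamma_{k}}\kappa(\gamma_{0},\dots,\gamma_{k})\,p_{\gamma_{0}}\,dp_{\gamma_{1}}\wedge\dots\wedge dp_{\gamma_{k}}
\]
descends to a closed form on $M$ representing $[\kappa]$, up to sign. By Lemma \ref{Partition}, its value on any $k$ vectors of unit $g(t)$-length is at most $k!\,C^{k}(1+t)^{-k/2}G_{\kappa}(C\sqrt{1+t})$. We may assume $k\leq n$. Integration over cycles representing $\alpha$ gives the result.
\end{proof}

\section{The cohomology estimate\label{Cohomology}}

Assume the hypotheses of Theorem \ref{Growth}, with $\eta\leq1/2$. Write $D(t)$ for the diameter, and put $\tau=\tau(t)=t^{1-\eta}$, so that $D^{2}\ll\tau\ll t$. Heat then spreads over $M$ in a time much shorter than $t$. This will let us recover the differential inequality that governs (\ref{heis}), up to integrable errors.

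Passing to a subsequential limit of $\nu_{x,t_{j};t}$ as $t_{j}\rightarrow\infty$, we obtain probability measures $\nu_{t}$ on $M$ such that $\nu_{s}=\int\nu_{y,t;s}\,d\nu_{t}(y)$ for $0\leq s<t<\infty$. They have smooth positive densities, and
\[
\frac{d}{dt}\int f\,d\nu_{t}=\int\square f\,d\nu_{t}.
\]
From now on, $\Vert\cdot\Vert$ denotes the $L^{2}$ norm determined by $g(t)$ and $\nu_{t}$.

\begin{lemma}
\label{Mixing}The following hold for all large $t$.
\begin{enumerate}
\item[(a)] If $\square f=0$ on $[t/2,t]$, then $f(\cdot,t)\leq\int f\,d\nu_{t/2}+e^{-t^{\eta}}\osc f(\cdot,t/2)$.
\item[(b)] Every Lipschitz function $f$ satisfies $\Vert f-\int f\,d\nu_{t}\Vert^{2}\leq3\tau\Vert\nabla f\Vert^{2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $D(s+\tau(s))=o(\sqrt{\tau(s)})$, estimate (\ref{grad}) shows for large $s$ that the oscillation of any solution drops by a factor of at least $16$ on $[s,s+\tau(s)]$. At least $t^{\eta}/2-1$ consecutive such intervals fit in $[t/2,t]$, and $\int f\,d\nu_{s}$ is constant. This proves (a).

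For (b), we may take $f$ smooth, and evolve it by the heat equation from $t$ to $t+\tau$. The integral operator $f\mapsto f(\cdot,t+\tau)-\int f\,d\nu_{t}$ has norm at most $1/8$ on $L^{\infty}$, and at most $2$ from $L^{1}(\nu_{t})$ to $L^{1}(\nu_{t+\tau})$. By Schur's test, its $L^{2}$ norm is at most $1/2$. So at least three quarters of the variance of $f$ is lost. The amount lost is $2\int_{t}^{t+\tau}\!\int|\nabla f|^{2}\,d\nu_{s}\,ds$, which is at most $2\tau\Vert\nabla f(\cdot,t)\Vert^{2}$ because $\square|\nabla f|^{2}\leq0$.
\end{proof}

It follows that forms which are orthonormal in $L^{2}$ and have small derivatives are nearly orthonormal at most points.

\begin{lemma}
\label{Frame}Let $t$ be large, and let $\psi^{1},\dots,\psi^{k}$ be smooth $L^{2}$-orthonormal $1$-forms. There is a function $\rho\geq0$ with $\Vert\rho\Vert^{2}\leq12\tau\sum\Vert\nabla\psi^{a}\Vert^{2}$ such that, for each $x$, some orthonormal vectors $E^{1},\dots,E^{k}\in T_{x}^{\ast}M\oplus\mathbb{R}^{k}$ satisfy $\sum|\psi^{a}(x)-E^{a}|^{2}=\rho(x)^{2}$.
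\end{lemma}

\begin{proof}
Regard $(\psi^{a}(x))$ as a linear map $\Psi:\mathbb{R}^{k}\rightarrow T_{x}^{\ast}M$. Put $S=(\Psi^{\top}\Psi)^{1/2}$ and $\rho=|S-I|$, using Hilbert--Schmidt norms. Write $\Psi=ES$ with $E$ an isometric embedding into $T_{x}^{\ast}M\oplus\mathbb{R}^{k}$. Then $|\Psi-E|=\rho$.

The map $\Psi\mapsto(\Psi^{\top}\Psi)^{1/2}$ is $\sqrt{2}$-Lipschitz in these norms \cite{AY}, so $|\nabla S|^{2}\leq2|\nabla\Psi|^{2}$ almost everywhere. Let $\bar{S}=\int S\,d\nu_{t}$. Since $\int S^{2}\,d\nu_{t}=I$, we have $0\leq\bar{S}\leq I$. Hence by Lemma \ref{Mixing}(b),
\[
\Vert\rho\Vert^{2}=2\tr(I-\bar{S})\leq2\tr(I-\bar{S}^{2})=2\Vert S-\bar{S}\Vert^{2}\leq12\tau\Vert\nabla\Psi\Vert^{2}.\qedhere
\]
\end{proof}

Let $\square_{d}=\partial_{t}+d\delta+\delta d$ be the Hodge heat operator. For $1$-forms, the Ricci term in the Bochner formula cancels the variation of the metric, leaving
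\begin{equation}
\square|\phi|^{2}=-2|\nabla\phi|^{2}+2\langle\square_{d}\phi,\phi\rangle.\label{Bochner}
\end{equation}
This cancellation is the basis of \cite{IK}, where it is credited to S.-C. Chu.

After multiplying the $\Phi^{a}$ by a common integer, we may assume that they have integer periods. Solve $\square_{d}\phi^{a}=0$ with $\phi^{a}(0)\in\Phi^{a}$. Each $\phi^{a}(t)$ is closed and represents $\Phi^{a}$, and $\sup|\phi^{a}|$ is nonincreasing. Define
\[
\omega=\sum_{i=1}^{m}\phi^{2i-1}\wedge\phi^{2i},\qquad\sigma=\sum_{i=1}^{m}\big(\nabla_{\phi^{2i}}\phi^{2i-1}-\nabla_{\phi^{2i-1}}\phi^{2i}\big).
\]
On $\tilde{M}$ we may write $\phi^{a}=dx^{a}$ with $\square x^{a}=0$. The form $\beta=\frac{1}{2}\sum(x^{2i-1}dx^{2i}-x^{2i}dx^{2i-1})$ satisfies $d\beta=\omega$ and $\square_{d}\beta=\sigma$. Hence $\square_{d}\omega=d\sigma$. By hypothesis $\omega(0)$ is exact on $M$, so we can solve
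\[
\square_{d}\xi=\sigma,\qquad d\xi(0)=\omega(0)
\]
on $M$. By uniqueness for $\square_{d}$, we have $d\xi=\omega$ for all time.

Let $P=(\langle\phi^{a},\phi^{b}\rangle)$ be the pointwise Gram matrix, and let $Q(t)=\int P\,d\nu_{t}$. The matrix $Q$ is positive definite, and it is nonincreasing by (\ref{Bochner}). Let $J$ be the standard skew matrix with $J_{2i-1,2i}=1$. We shall track the quantities
\begin{gather*}
u=-\tfrac{1}{2}\log\det Q,\qquad h=u^{\prime}\geq0,\\
W=\tfrac{1}{2}\tr(JQJ^{\top}Q),\qquad q=\min_{v\in\mathbb{R}^{2m}}\Big\Vert\xi+\sum v_{a}\phi^{a}\Big\Vert^{2}.
\end{gather*}
All are smooth in $t$, and $W$ is nonincreasing.

\begin{lemma}
\label{Periods}For all large $t$, one has $P(\cdot,t)\leq2Q(t/2)$. Moreover, there is $C$ such that for large $t$ and all $\alpha_{b}$ as in Theorem \ref{Growth},
\[
e^{u(t/2)}\leq C\prod_{b}L_{\alpha_{b}}(g(t))\qquad\text{and}\qquad e^{u(t/2)}\leq CD(t)^{2m}.
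\]
\end{lemma}

\begin{proof}
For $v\in\mathbb{R}^{2m}$, let $\mu(v)=\sup|\sum v_{a}\phi^{a}(t)|^{2}$. Let $A_{b}=(\langle\Phi^{a},\alpha_{b}\rangle)_{a}\in\mathbb{Z}^{2m}$ and $L_{b}=L_{\alpha_{b}}(g(t))$. Then
\begin{equation}
|\det(A_{b})|\geq1,\qquad(v\cdot A_{b})^{2}\leq L_{b}^{2}\,\mu(v),\qquad\mu(v)\leq C|v|^{2}.\label{periods}
\end{equation}
Since $\pi_{1}(M)$ is generated by loops of length at most $2D(t)$, one possible choice of the $\alpha_{b}$ has all $L_{b}\leq2D(t)$. For this choice $|A_{b}|\leq CD(t)$, so Cramer's rule gives
\[
|v|^{2}\leq CD(t)^{4m}\mu(v)\leq Ct^{2m}\mu(v).
\]
The function $|\sum v_{a}\phi^{a}|^{2}$ is a subsolution bounded by $C|v|^{2}$. So Lemma \ref{Mixing}(a) gives
\[
\mu(v)\leq v^{\top}Q(t/2)v+Ct^{2m}e^{-t^{\eta}}\mu(v).
\]
Thus $\mu(v)\leq2v^{\top}Q(t/2)v$ for large $t$, which is the first claim. For any choice of the $\alpha_{b}$, (\ref{periods}) now implies $\sum_{b}L_{b}^{-2}A_{b}A_{b}^{\top}\leq4m\,Q(t/2)$. Taking determinants proves the second claim, and the third follows by choosing $L_{b}\leq2D(t)$.
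\end{proof}

The main step is to show that $\log q$ grows essentially no faster than $u$. The sharp exponent depends on the coefficient of $hq$ below being close to $1$.

\begin{lemma}
\label{ODE}Put $Z(t)=\tau(t)W(t/2)$. There is an absolute constant $C$ such that for all large $t$ and all $\theta\in(0,1/2]$,
\begin{equation}
q^{\prime}+\frac{\theta}{2}W\leq h\Big((1+C\theta)q+\frac{CZ}{\theta}\Big).\label{key}
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$. By the normal form for skew matrices, the real span of the $\phi^{a}$ has an $L^{2}$-orthonormal basis $\psi^{1},\dots,\psi^{2m}$ such that
\[
\sum\phi^{2i-1}\wedge\phi^{2i}=\sum\lambda_{2i}\,\psi^{2i-1}\wedge\psi^{2i}
\]
in the exterior square of this span, with constants $\lambda_{2i}>0$. Set $\lambda_{2i-1}=\lambda_{2i}$. Then
\begin{gather*}
\sigma=\sum_{i}\lambda_{2i}\big(\nabla_{\psi^{2i}}\psi^{2i-1}-\nabla_{\psi^{2i-1}}\psi^{2i}\big),\\
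W=\sum_{i}\lambda_{2i}^{2},\qquad e^{-u}=\prod_{i}\lambda_{2i},\qquad h=\sum_{a}\Vert\nabla\psi^{a}\Vert^{2}.
\end{gather*}
The last identity follows from (\ref{Bochner}) and $h=-\frac{1}{2}\tr(Q^{-1}Q^{\prime})$. We note for later use that
\begin{equation}
W\geq me^{-2u/m}.\label{AMGM}
\end{equation}
By Lemma \ref{Periods} and the monotonicity of $Q$, we have pointwise
\[
F^{2}:=\sum_{a}\lambda_{a}^{2}|\psi^{a}|^{2}=\tr(JQJ^{\top}P)\leq4W(t/2).
\]
In particular, $F+\sqrt{W}\leq3\sqrt{Z/\tau}$.

Let $\zeta=\xi+\sum v_{a}\phi^{a}$ be the minimizer defining $q(t)$, and put $Y=2\Vert\nabla\zeta\Vert^{2}$. Then $d\zeta=\omega$, and $\zeta$ is $L^{2}$-orthogonal to every $\psi^{a}$. Because $v$ is a critical point, we may hold it fixed when differentiating $q$. So (\ref{Bochner}) gives $q^{\prime}=-Y+2\int\langle\sigma,\zeta\rangle\,d\nu_{t}$. Each $\nabla\psi^{a}$ is symmetric, since $\psi^{a}$ is closed. Writing $\psi\odot\zeta=\frac{1}{2}(\psi\otimes\zeta+\zeta\otimes\psi)$, we obtain from Cauchy--Schwarz
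\begin{equation}
q^{\prime}\leq-Y+2\sqrt{hX},\qquad X:=\sum_{a}\lambda_{a}^{2}\Vert\psi^{a}\odot\zeta\Vert^{2}.\label{qprime}
\end{equation}

We first bound $Y$ from below. Norm $2$-forms so that $|E^{1}\wedge E^{2}|=1$ for orthonormal $E^{1},E^{2}$. The skew part of $\nabla\zeta$ has squared tensor norm $|\omega|^{2}/2$, so $Y\geq\Vert\omega\Vert^{2}$. Apply Lemma \ref{Frame} to the $\psi^{a}$, and write
\[
\psi^{a}\wedge\psi^{b}-E^{a}\wedge E^{b}=\psi^{a}\wedge(\psi^{b}-E^{b})+(\psi^{a}-E^{a})\wedge E^{b}.
\]
This gives $|\omega|\geq\sqrt{W}-(F+\sqrt{W})\rho$, where $\Vert\rho\Vert^{2}\leq12\tau h$. Hence
\begin{equation}
\sqrt{W}\leq\sqrt{Y}+C\sqrt{Zh}.\label{WY}
\end{equation}

Next we bound $X$. If $q>0$, apply Lemma \ref{Frame} to $\psi^{0}=\zeta/\sqrt{q}$ together with $\psi^{1},\dots,\psi^{2m}$. This produces new $E^{a}$ and $\rho$, with $\Vert\rho\Vert^{2}\leq12\tau(h+Y/q)$. For $a\geq1$ we have $|E^{a}\odot E^{0}|^{2}=1/2$. The same splitting, with $\odot$ in place of $\wedge$, therefore gives
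\[
\Big(\sum_{a\geq1}\lambda_{a}^{2}|\psi^{a}\odot\psi^{0}|^{2}\Big)^{1/2}\leq\sqrt{W}+(F+\sqrt{W})\rho.
\]
Thus $\sqrt{X}\leq\sqrt{qW}+C\sqrt{Z}(\sqrt{qh}+\sqrt{Y})$. This also holds if $q=0$, for then $X=0$.

Inserting this bound and (\ref{WY}) into (\ref{qprime}), we find
\begin{align*}
q^{\prime}&\leq-Y+2\sqrt{hY}\big(\sqrt{q}+C\sqrt{Z}\big)+Ch\sqrt{Zq}\\
&\leq-\theta Y+\frac{h}{1-\theta}\big(\sqrt{q}+C\sqrt{Z}\big)^{2}+Ch\sqrt{Zq}.
\end{align*}
Finally, $2\sqrt{Zq}\leq\theta q+Z/\theta$, and (\ref{WY}) implies $Y\geq W/2-CZh$. These yield (\ref{key}).
\end{proof}

\begin{proof}
[Proof of Theorem \ref{Growth}]We use (\ref{key}) twice, on an interval $[t_{0},\infty)$ with $t_{0}$ large. First take $\theta(t)=t^{-\eta/3}$, so that $\tau=\theta^{3}t$, and put $B(t)=\frac{1}{2}\int_{1}^{t}\theta W\,ds$. Since $\theta$ and $W$ are nonincreasing, integration over $[1,t/2]$ shows that $B\geq\theta tW(t/2)/8$ for $t\geq4$. That is, $Z\leq8\theta^{2}B$. Hence
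\[
(q+B)^{\prime}\leq(1+C\theta)\,u^{\prime}\,(q+B).
\]
By Lemma \ref{Periods}, the nondecreasing function $u$ is $O(\log t)$. Integration by parts then shows that $\int_{t_{0}}^{\infty}\theta u^{\prime}\,dt<\infty$. Therefore $q+B\leq Ce^{u}$, and so $q+Z\leq Ce^{u}$.

Now take $\theta=1/2$ in (\ref{key}) to get $W/4\leq-q^{\prime}+Cu^{\prime}e^{u}$. Integrate, using $q\geq0$, the monotonicity of $W$ and $u$, and (\ref{AMGM}):
\[
m(t-t_{0})e^{-2u(t)/m}\leq\int_{t_{0}}^{t}W\,ds\leq Ce^{u(t)}.
\]
Thus $e^{u(t)}\geq ct^{m/(m+2)}$ for large $t$, and Lemma \ref{Periods} gives both assertions for large $t$. On a bounded time interval the systole is bounded below, so they hold there after decreasing $c$.
\end{proof}

\begin{proof}
[Proof of Corollary \ref{Diameter}]Here the flow is again arbitrary. Since $\Gamma_{2D(t)}(x,t)=\pi_{1}(M,x)$, part (c) follows from Theorem \ref{Loops}(b). For the other parts we may pass to finite covers, because a connected cover of degree $d$ has diameter between $D(t)$ and $2dD(t)$. Recall that a finitely generated virtually nilpotent group has a torsion-free nilpotent subgroup of finite index.

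(a) By (c) and continuity at $t=0$, we may assume that $\pi_{1}(M)$ is virtually nilpotent. As it is infinite, a finite cover of $M$ has a nonzero class $\Phi\in H^{1}$ with integer periods. On this cover, at each time, $\Phi$ is nonzero on some loop of length at most twice the diameter. By (\ref{Bochner}), $\Phi$ has representatives bounded uniformly in $t$. So the diameter is bounded below, as in \cite{IK}.

(b) If the second alternative fails, then $D(t)=O(t^{1/2-\eta})$ for some $\eta>0$. By (c), after passing to a finite cover, $G_{1}=\pi_{1}(M)$ is torsion-free, nilpotent, nonabelian, and of Hirsch length at most $n$. Let $G_{j}$ be its lower central series. The group $G_{2}/G_{3}$ has positive rank, since otherwise $G_{2}$ would be finite and hence trivial. It follows that $b_{1}(M)\leq n-1$. Sullivan's exact sequence \cite{S,Lambe}
\[
0\rightarrow\operatorname{Hom}(G_{2}/G_{3},\mathbb{Q})\rightarrow\Lambda^{2}H^{1}(M;\mathbb{Q})\overset{\cup}{\longrightarrow}H^{2}(M;\mathbb{Q})
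\]
shows that the cup product has a nonzero kernel. A nonzero element of it can be written as $\sum_{i=1}^{m}\Phi^{2i-1}\wedge\Phi^{2i}$ with independent rational classes $\Phi^{a}$, where $2m\leq n-1$. Since $1/(2m+4)\geq\delta_{n}$, Theorem \ref{Growth} gives the first alternative.
\end{proof}

\section{Concluding remarks\label{Conclusion}}

The exponents in Theorem \ref{Loops}(b), Theorem \ref{Growth}, and Corollary \ref{Diameter} cannot be improved, and flat tori show that the bound on the Hirsch length is exact. The constant $\varepsilon_{n}$ is ineffective, because the theorem quoted from \cite{BGT} is. We have not settled the following questions about immortal solutions.

\medskip

\noindent\textbf{Problem 1. }What is the best exponent in Theorem \ref{Loops}(a)? The fiber of (\ref{heis}) has length comparable to $t^{-m/(2m+4)}$. Does every loop of infinite order in $\pi_{1}(M)$ have length at least $c(1+t)^{-1/2}$, in all dimensions?

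\medskip

\noindent\textbf{Problem 2. }Corollary \ref{Diameter}(b) leaves room for a diameter that is nearly $\sqrt{t}$ at some times and much smaller than $t^{\delta_{n}}$ at others. Does its first alternative always hold?

\medskip

\noindent\textbf{Problem 3. }If $\alpha$ has nonzero image in $H_{k}(\pi_{1}(M);\mathbb{R})$, is $V_{\alpha}(g(t))$ bounded below on $[0,\infty)$, whatever the growth of the cocycles that detect it?

\end{document}
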